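\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cyl}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\d}{\mathop{}\!\mathrm{d}}
\newcommand{\step}[2]{\par\vspace{3mm}\noindent\textbf{Step #1:} \textit{#2}\par}

\begin{document}

\title[Stable solutions in arbitrary domains]{Stable solutions to semilinear elliptic equations in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $L^\infty$ estimate for stable solutions to $-\Delta u=f(u)$, with $f$ positive, nondecreasing, and convex, that holds in every bounded open set of $\R^n$ in the optimal range $n\le 9$. No regularity of the boundary is required, and the bound is the same for all domains. The only additional hypothesis is that $tf'(t)/f(t)$ exceed a dimensional constant at one point, as happens whenever $f$ is not polynomially bounded. For these nonlinearities, and for the regularly varying ones, Brezis' question on the boundedness of extremal solutions thus has a positive answer in every bounded open set.

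The main step is to show that, for convex nonlinearities, the interior boundedness theorem of Cabr\'e, Figalli, Ros-Oton, and Serra remains true for stable \emph{subsolutions}.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded open set, on which we make no further assumption, and let $f$ be a $C^1$ function. This paper deals with stable solutions of
\begin{equation}\label{eq:main}
-\Delta u=f(u)\quad\text{in }\Omega .
\end{equation}
Our aim is to bound them from above, in the optimal range of dimensions, by a constant that does not depend on $\Omega$.

Cabr\'e, Figalli, Ros-Oton, and Serra~\cite{CFRS} proved that stable solutions are H\"older continuous in the interior when $n\le 9$ and $f\ge0$. If $f$ is also nondecreasing and convex, $u=0$ on $\partial\Omega$, and $\Omega$ is of class $C^3$, their estimate holds up to the boundary. This answered a question of Brezis~\cite{Brezis} on extremal solutions. In order to lower the requirement on the domain, Erneta~\cite{Erneta1} extended the interior theory to operators with variable coefficients, and left open how much regularity of $\partial\Omega$ is really needed. He later reached $C^{1,1}$ domains in~\cite{Erneta2}. We show that, for a large class of convex nonlinearities, boundedness needs no regularity at all.

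The obstacle to such a result lies in the test functions. The proofs that reach dimension nine for general $f$ insert $x\cdot\nabla u$ and $|\nabla u|$ in the stability inequality. These functions do not vanish on $\partial\Omega$, and so the boundary has to be treated by comparison with a hyperplane. This is not possible in a general Lipschitz domain. We proceed differently: we extend $u$ by zero and regard it as a subsolution in the whole space. The price is that the equation can no longer be differentiated.

The subject goes back to Crandall and Rabinowitz~\cite{CR}, who obtained boundedness for $n\le9$ for exponential and power-type nonlinearities, and to Nedev~\cite{Nedev}, who covered all convex nonlinearities for $n\le3$. Both works use test functions of the form $g(u)$, which are insensitive to the shape of the boundary. To reach dimension nine, however, this method has required $f$ to behave asymptotically like one of the model nonlinearities. Dimension four was settled by Cabr\'e~\cite{Cabre4} and Villegas~\cite{Villegas}. Recently, Huang, Zhou, and Zou~\cite{HZZ} removed the sign condition on $f$ from the interior estimate, and Xiao~\cite{Xiao} found the optimal interior result for the fractional Laplacian and convex $f$. See~\cite{CabreSurvey,Dupaigne} for further background.

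\subsection{The setting. Stability}
A \emph{solution} of~\eqref{eq:main} is a function $u\in H^1(\Omega)\cap L^\infty(\Omega)$ satisfying the equation weakly. A \emph{subsolution} is a function in the same class with $-\Delta u\le f(u)$ weakly. In both cases, we call $u$ \emph{stable} if
\begin{equation}\label{stable}
\int_\Omega f'(u)\xi^2\d x\le\int_\Omega|\nabla\xi|^2\d x\quad\text{for all }\xi\in H^1_0(\Omega).
\end{equation}
The condition $u\le t_0$ on $\partial\Omega$ means that $(u-t_0)_+\in H^1_0(\Omega)$.

We will also consider the problem
\begin{equation}\label{gelfand}
-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad 0\le u\in H^1_0(\Omega)\cap L^\infty(\Omega),
\end{equation}
under the usual assumptions
\begin{equation}\label{hyp:f}
f\in C^1([0,\infty))\text{ is positive, nondecreasing, and convex,}\qquad\lim_{t\to\infty}\frac{f(t)}{t}=\infty .
\end{equation}
The supremum $\lambda^*$ of the parameters for which~\eqref{gelfand} is solvable is positive and finite. For $\lambda<\lambda^*$ there is a minimal solution $u_\lambda$, which is stable and nondecreasing in~$\lambda$. Appendix~\ref{app:minimal} checks these facts for general open sets. The \emph{extremal solution} is $u^*:=\lim_{\lambda\uparrow\lambda^*}u_\lambda$, and Brezis' question is whether it is bounded for $n\le9$.

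\subsection{Main results}
We assume $n\ge2$ throughout. A constant is \emph{dimensional} if it depends only on $n$. Unless we say otherwise, $C$ stands for a dimensional constant that may change from line to line.

Our main result is the following estimate, in which the domain plays no role.

\begin{theorem}\label{thm:main}
Let $n\le9$. There are dimensional constants $K$ and $C$ with the following property.

Let $\Omega\subset\R^n$ be a bounded open set, and let $f\in C^1(\R)$ be positive, nondecreasing, and convex in $[t_0,\infty)$. Let $u$ be a stable solution of $-\Delta u=f(u)$ in $\Omega$, with $u\le t_0$ on $\partial\Omega$. If $t>t_0$ satisfies
\begin{equation}\label{steep}
(t-t_0)f'(t)\ge Kf(t),
\end{equation}
then
\begin{equation}\label{bound}
u\le t+C\,\frac{f(t)}{f'(t)}\quad\text{in }\Omega .
\end{equation}
\end{theorem}

Condition~\eqref{steep} concerns a single value of $t$, and it is unchanged when $f$ is multiplied by a positive constant. If it fails for every $t$, then $f(t)=O(t^K)$ at infinity. The theorem therefore applies to every convex nonlinearity that is not polynomially bounded, however irregular its growth may be. Notice also that the boundary values need not be constant. For $f(u)=\lambda e^u$ we may take $t=t_0+K$, and we obtain
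\[
\sup_\Omega u\le\sup_{\partial\Omega}u+C
\]
for every bounded open set and every $\lambda>0$. To our knowledge, even this case is new.

For extremal solutions we have the following consequence.

\begin{theorem}\label{thm:extremal}
Let $n\le9$, let $\Omega\subset\R^n$ be a bounded open set, and let $f$ satisfy~\eqref{hyp:f}. Assume one of the following conditions:
\begin{enumerate}[label={\rm(\alph*)}]
\item $tf'(t)\ge Kf(t)$ for some $t>0$, with $K$ as in Theorem~\ref{thm:main};
\item $tf'(t)/f(t)$ has a finite limit as $t\to\infty$.
\end{enumerate}
Then $u^*\in H^1_0(\Omega)\cap L^\infty(\Omega)$. In case {\rm(a)}, $\|u^*\|_{L^\infty(\Omega)}$ is bounded by a constant depending only on $n$ and $f$. If $\Omega$ is a Lipschitz domain, then $u^*$ is H\"older continuous in $\overline\Omega$.
\end{theorem}

The new part is (a). Case (b) follows from the classical arguments of~\cite{CR,Nedev}, and we include it to delimit what is left. One class of nonlinearities is \emph{not} covered: those for which $tf'(t)/f(t)$ stays below $K$ and has no limit. We do not know whether Theorem~\ref{thm:extremal} holds for them; see Remark~\ref{rem:window}.

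The range $n\le9$ is optimal in both theorems, since $u^*=-2\log|x|$ when $n\ge10$, $f(u)=e^u$, and $\Omega=B_1$; see~\cite{BV}. In fact, Peng, Tao, and Zou~\cite{PTZ} have shown that for $n\ge10$ every smooth bounded convex domain carries a singular extremal solution for a suitable $f$.

These results rest on an interior estimate for subsolutions. It requires no growth condition on $f$, and its constant is independent of the nonlinearity.

\begin{theorem}\label{thm:sub}
Let $n\le9$, and let $f\in C^1(\R)$ be nonnegative, nondecreasing, and convex. Let $u$ be a stable subsolution of $-\Delta u=f(u)$ in $B_1\subset\R^n$.

Then
\begin{equation}\label{sub:morrey}
\int_{B_\rho(x)}f(u)\le C\rho^{\,n-2+1/4}\,\|f(u)\|_{L^1(B_1)}\quad\text{for all }B_\rho(x)\subset B_{1/2},
\end{equation}
and
\begin{equation}\label{sub:sup}
\operatorname*{ess\,sup}_{B_{1/4}}u\le C\big(\|u_+\|_{L^1(B_1)}+\|f(u)\|_{L^1(B_1)}\big),
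\end{equation}
where $C$ is a dimensional constant.
\end{theorem}

Thus one may subtract an arbitrary nonnegative measure from the right-hand side of the equation without affecting the critical dimension. The case of constant $f$ shows that the last term in~\eqref{sub:sup} is necessary, and that subsolutions need not be continuous. For solutions, $\|f(u)\|_{L^1}$ is locally controlled by $\|u\|_{L^1}$, and~\eqref{sub:morrey} gives back the interior H\"older estimate of~\cite{CFRS} for nondecreasing convex $f$.

\subsection{Structure of the proof}
The extension of $u$ by zero is a subsolution in $\R^n$, but it is not stable there, because~\eqref{stable} only allows test functions vanishing on $\partial\Omega$. The next definition isolates what survives. In it, $w$ and $V$ play the roles of $f(u)$ and $f'(u)$.

\begin{definition}\label{def:adm}
Let $B$ be a ball and $\varepsilon\ge0$. Let $v,w\in H^1(B)\cap L^\infty(B)$ and $V\in L^\infty(B)$ be Borel functions, with $w,V\ge0$. The triple $(v,w,V)$ is \emph{$\varepsilon$-admissible} in $B$ if
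\begin{gather}
-\Delta v\le w\quad\text{weakly in }B,\label{A1}\\
w(x)-w(y)\le V(x)\big(v(x)-v(y)\big)\quad\text{for all }x,y\in B,\label{A2}\\
s\int_BV(w+s)\eta^2\le(1+\varepsilon)\int_B(w+s)^2|\nabla\eta|^2\quad\text{for all }s>0,\ \eta\in C_c^\infty(B).\label{A3}
\end{gather}
\end{definition}

Dividing~\eqref{A3} by $s^2$ and letting $s\to\infty$, we get stability up to a factor:
\begin{equation}\label{A4}
\int_BV\xi^2\le(1+\varepsilon)\int_B|\nabla\xi|^2\quad\text{for all }\xi\in H^1_0(B).
\end{equation}

The first of our two key propositions removes the boundary. It applies to all balls of $\R^n$, whether or not they meet $\partial\Omega$.

\begin{proposition}\label{prop:boundary}
Let $f\in C^1([0,\infty))$ be positive, nondecreasing, and convex. Let $0\le u\in H^1_0(\Omega)$ be a stable solution of~\eqref{eq:main}, extended by zero to $\R^n$. Let $t>0$ satisfy $tf'(t)>f(t)$, let $M\ge\max\{t,\|u\|_{L^\infty}\}$, and set
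\[
w:=f(\max\{u,t\}),\qquad V:=f'(u)\ind_{\{u>t\}},\qquad a:=t-\frac{f(t)}{f'(t)} .
\]

Then $(u,w,V)$ is $\varepsilon$-admissible in every ball of radius $R$ in $\R^n$, where
\begin{equation}\label{eps}
1+\varepsilon=\frac{M^2+tf(t)R^2}{a^2}.
\end{equation}
\end{proposition}

The second proposition is the estimate for admissible triples. We fix $\alpha:=1/4$, denote by $(v)_B$ the average of $v$ in $B$, and use the Morrey norm
\[
[w]_B:=\sup_{B_\rho(x)\subset B}\rho^{2-n-\alpha}\int_{B_\rho(x)}w .
\]

\begin{proposition}\label{prop:morrey}
Let $n\le9$. There is a dimensional $\varepsilon_0\in(0,1)$ such that every $\varepsilon_0$-admissible triple $(v,w,V)$ in $B_1$ satisfies
\begin{equation}\label{morrey}
[w]_{B_{1/2}}+\|w\|_{L^2(B_{1/8})}\le C\|w\|_{L^1(B_1)}
\end{equation}
and
\begin{equation}\label{upper}
v(x)\le(v)_{B_{1/4}(x)}+C\|w\|_{L^1(B_1)}\quad\text{for a.e. }x\in B_{1/4},
\end{equation}
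where $C$ is a dimensional constant.
\end{proposition}

To prove it, we need a substitute for the test function $x\cdot\nabla u$. We use the \emph{corrected radial derivative} $\DD=\Lambda-r\partial_r$, where $\Lambda$ is the Dirichlet-to-Neumann operator of the unit ball, acting on each sphere centered at the origin. This operator, and its combination with the convexity of $f$, appear in the work of Xiao~\cite{Xiao}, who applies it to solutions of the fractional equation. Here we apply it not to $v$, but to the potential $\psi$ of $w$, defined by $-\Delta\psi=w$. The resulting function $c=\DD\psi$ is nonnegative, belongs to $H^1$ away from the origin, and satisfies $\DD w\le Vc$. This last inequality uses only~\eqref{A1} and~\eqref{A2}, and it replaces the linearized equation. Testing~\eqref{A4} with $c$, we arrive at the familiar constant $(n-2)(10-n)/4$.

Since $\varepsilon>0$, the gradient terms in this computation do not cancel exactly. We control the remainder through an $L^2$ estimate for $w$, which is where the full strength of~\eqref{A3} is used. For $\varepsilon=0$, inequality~\eqref{A3} is a variant of Nedev's estimate~\cite{Nedev}. A related local $L^1$ bound for $f'(u)f(u)$ is due to Figalli and Franceschini~\cite[Proposition~5.1]{FF}.

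Finally, the constant in~\eqref{eps} is close to $1$ only if $M$ is close to $t$. Hence the two propositions do not bound $u$ directly. They show instead that $\|u\|_{L^\infty}$ cannot lie in a certain interval just above $t$. As the maximum varies continuously along the branch of minimal solutions, it can never cross this interval.

\subsection{Outline of the article}
Section~\ref{sec:prelim} collects some elementary facts. In Section~\ref{sec:boundary} we prove Proposition~\ref{prop:boundary}. The $L^2$ estimate is in Section~\ref{sec:l2}, and the weighted estimate for $c$ in Section~\ref{sec:radial}. We combine them in Section~\ref{sec:morrey} to obtain Proposition~\ref{prop:morrey} and Theorem~\ref{thm:sub}. Section~\ref{sec:main} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:extremal}. Appendix~\ref{app:minimal} deals with minimal solutions, and Appendix~\ref{app:regular} with regularly varying nonlinearities.

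\section{Preliminaries: Scaling and mean values}\label{sec:prelim}

Admissibility passes to smaller balls and to larger values of $\varepsilon$. It is also invariant under scaling: if $(v,w,V)$ is $\varepsilon$-admissible in $B_R(x_0)$ and $\kappa>0$, then
\begin{equation}\label{scaling}
\tilde v=\kappa\,v(x_0+R\,\cdot),\qquad\tilde w=\kappa R^2w(x_0+R\,\cdot),\qquad\tilde V=R^2V(x_0+R\,\cdot)
\end{equation}
form an $\varepsilon$-admissible triple in $B_1$. Moreover, $[\tilde w]_{B_1}=\kappa R^\alpha[w]_{B_R(x_0)}$.

\begin{lemma}\label{lem:mean}
Let $v\in H^1(B)$ and $0\le w\in L^\infty(B)$ satisfy~\eqref{A1}. If $x$ is a Lebesgue point of $v$ and $B_\rho(x)\subset B$, then
\[
v(x)\le(v)_{B_\rho(x)}+C\rho^\alpha[w]_B .
\]
\end{lemma}

\begin{proof}
We may take $x=0$. For $r<\rho$, we test~\eqref{A1} with $(r^2-|y|^2)_+$ to obtain
\[
\frac{\d}{\d r}(v)_{B_r}=\frac1{r|B_r|}\int_{B_r}y\cdot\nabla v\d y\ge-\frac r2\,(w)_{B_r}\ge-Cr^{\alpha-1}[w]_B .
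\]
It remains to integrate over $(0,\rho)$.
\end{proof}

\section{Removing the boundary}\label{sec:boundary}

We start by testing the stability inequality with a convex function of $u$. For a convex function $g$, we denote by $g'$ its left derivative.

\begin{lemma}\label{lem:convex}
Let $u$ be a stable subsolution of~\eqref{eq:main}, and let $g\colon\R\to\R$ be convex and nondecreasing, with $g(u)\ge0$. If $\eta\in C_c^\infty(\R^n)$ and $g(u)\eta\in H^1_0(\Omega)$, then
\begin{equation}\label{convex:test}
\int_\Omega\big(f'(u)g(u)-f(u)g'(u)\big)g(u)\eta^2\le\int_\Omega g(u)^2|\nabla\eta|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Convolving $g$ with mollifiers supported in $(0,1/k)$, we get smooth convex nondecreasing functions $g_k$ such that $g_k'\to g'$ pointwise and locally boundedly. We test $-\Delta u\le f(u)$ with $g_k'(u)g(u)\eta^2\ge0$, discard the nonnegative term containing $g_k''$, and let $k\to\infty$. This gives
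\[
\int_\Omega\nabla g(u)\cdot\nabla\big(g(u)\eta^2\big)\le\int_\Omega f(u)g'(u)g(u)\eta^2 .
\]
The left-hand side equals $\int_\Omega|\nabla(g(u)\eta)|^2-g(u)^2|\nabla\eta|^2$, and we conclude by~\eqref{stable} with $\xi=g(u)\eta$.
\end{proof}

In the interior, the choice $g=f+s$ yields~\eqref{A3} with $\varepsilon=0$. Near the boundary this choice is not allowed. The idea is to replace the constant $s$ by a multiple of $u$, which vanishes on $\partial\Omega$ and is almost constant in $\{u>t\}$.

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
We check the three conditions of Definition~\ref{def:adm}.

\step{1}{We prove~\eqref{A1} and~\eqref{A2}.}

Given $0\le\phi\in C_c^\infty(\R^n)$, we test the equation with $\phi\min\{ku,1\}\in H^1_0(\Omega)$. Dropping the nonnegative term $k\phi|\nabla u|^2\ind_{\{ku<1\}}$, we have
\[
\int_\Omega\min\{ku,1\}\nabla u\cdot\nabla\phi\le\int_\Omega f(u)\phi\le\int_{\R^n}w\phi .
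\]
Letting $k\to\infty$ gives $-\Delta u\le w$ in $\R^n$. Condition~\eqref{A2} holds because $z\mapsto f(\max\{z,t\})$ is convex, with left derivative $f'(z)\ind_{\{z>t\}}$.

\step{2}{We prove~\eqref{A3}.}

Let $s>0$ and let $\eta$ be a test function in a ball of radius $R$. We set
\[
\sigma:=\frac{f(t)+s}{a},\qquad g(z):=f(\max\{z,t\})-f(t)+\sigma z .
\]
Since $g(0)=0$, we have $g(u)\eta\in H^1_0(\Omega)$, and Lemma~\ref{lem:convex} applies.

In $\{u>t\}$, by convexity and since $f(t)=f'(t)(t-a)$,
\[
f(u)\le f(t)+f'(u)(u-t)\le f'(u)(u-a).
\]
Therefore, in this set,
\[
f'(u)g(u)-f(u)g'(u)=-f(t)V+\sigma\big(uf'(u)-f(u)\big)\ge\big(\sigma a-f(t)\big)V=sV .
\]
In $\Omega\cap\{u\le t\}$ we have instead
\[
\big(f'(u)g(u)-f(u)g'(u)\big)g(u)=\sigma^2u\big(uf'(u)-f(u)\big)\ge-\sigma^2tf(t).
\]
Substituting in~\eqref{convex:test} and using the Poincar\'e inequality $\int\eta^2\le R^2\int|\nabla\eta|^2$, we find
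\begin{equation}\label{almostA3}
s\int_{\R^n}Vg(u)\eta^2\le\int_{\R^n}\big(g(u)^2+\sigma^2tf(t)R^2\big)|\nabla\eta|^2 .
\end{equation}

Now we compare
\[
g(u)=\big(w-f(t)\big)+\sigma u\qquad\text{with}\qquad w+s=\big(w-f(t)\big)+\sigma a .
\]
As $w\ge f(t)$ and $a\le t\le M$, we have $g(u)\ge w+s$ in $\{u>t\}$, while
\[
g(u)\le\frac Ma(w+s)\quad\text{and}\quad\sigma\le\frac{w+s}a\quad\text{in }\R^n .
\]
With these bounds,~\eqref{almostA3} becomes~\eqref{A3}, with the constant~\eqref{eps}.
\end{proof}

\section{The $L^2$ estimate}\label{sec:l2}

Here we show that the Morrey norm of $w$ controls its $L^2$ norm. There is no restriction on the dimension in this section.

\begin{lemma}\label{lem:l2}
Let $(v,w,V)$ be $1$-admissible in $B_1$. Then
\[
\int_{B_r}w^2\le Cr^{\,n-4+2\alpha}[w]_{B_1}^2\quad\text{for all }r\le1/4 .
\]
\end{lemma}

\begin{proof}
By the scaling~\eqref{scaling} with $R=4r$, we may assume that $r=1/4$ and $[w]_{B_1}=1$. Let $z:=w+1$.

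\step{1}{We prove that $z^{8/7}\le C(1+V)$ a.e.\ in $B_{1/2}$.}

Let $x\in B_{1/2}$ be a Lebesgue point of $v$, and let $\rho\le1/2$. Averaging~\eqref{A2} over $y\in B_\rho(x)$ and applying Lemma~\ref{lem:mean}, we get
\[
w(x)\le(w)_{B_\rho(x)}+V(x)\big(v(x)-(v)_{B_\rho(x)}\big)\le C\rho^{\alpha-2}+C\rho^\alpha V(x).
\]
The choice $\rho=\frac12(1+V(x))^{-1/2}$ gives $w(x)\le C(1+V(x))^{1-\alpha/2}$. Since $1-\alpha/2=7/8$, the claim follows.

\step{2}{Conclusion.}

Take $\phi\in C_c^\infty(B_{1/2})$ with $0\le\phi\le1$ and $\phi=1$ in $B_{1/4}$. We use Step~1, then~\eqref{A3} with $s=1$ and $\eta=\phi^{15}$, and finally H\"older's inequality:
\[
\int z^{15/7}\phi^{30}\le C\int(1+V)z\,\phi^{30}\le C+C\int z^2\phi^{28}\le C+C\Big(\int z^{15/7}\phi^{30}\Big)^{14/15}.
\]
The left-hand side is finite, hence bounded by a dimensional constant. As $15/7>2$, this proves the lemma.
\end{proof}

\section{The weighted estimate for the corrected radial derivative}\label{sec:radial}

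In this section we write
\[
N:=n-2,\qquad x=r\theta,\qquad r=e^\tau,\qquad\theta\in\partial B_1 .
\]
We regard functions in $B_1\setminus\{0\}$ as functions on the half-cylinder $\cyl:=(-\infty,0)\times\partial B_1$. Integrals and Sobolev norms on $\cyl$ refer to the product metric, whose gradient is $\nabla_{\cyl}=(\partial_\tau,\nabla_\theta)$.

The Dirichlet-to-Neumann operator $\Lambda$ multiplies each spherical harmonic of degree $j$ by $j$. It is self-adjoint and nonnegative in $L^2(\partial B_1)$, and $\Lambda(\Lambda+N)=-\Delta_\theta$. In particular, $\|\Lambda\phi\|_{L^2}\le\|\nabla_\theta\phi\|_{L^2}$. Setting
\[
\DD:=\Lambda-\partial_\tau ,
\]
we have the factorization
\begin{equation}\label{factor}
-r^2\Delta=-\partial_\tau^2-N\partial_\tau-\Delta_\theta=(\Lambda+N+\partial_\tau)\,\DD .
\end{equation}

The operator $\DD$ has a second description. For $\phi\in H^1(B_1)$ and $h>0$, let
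\[
P_h\phi(\tau,\cdot):=e^{-h\Lambda}\phi(\tau+h,\cdot)\quad\text{for }\tau<-h .
\]
Thus $P_h\phi(x)$ is the value at $x$ of the harmonic function that agrees with $\phi$ on the sphere of radius $e^h|x|$. In other words, it is the average of $\phi$ on this sphere with respect to a probability measure, given by the Poisson kernel. Writing
\[
\phi-P_h\phi=(1-e^{-h\Lambda})\phi-e^{-h\Lambda}\big(\phi(\cdot+h)-\phi\big),
\]
we see that
\begin{equation}\label{generator}
\frac{\phi-P_h\phi}{h}\to\DD\phi\quad\text{in }L^2_{\rm loc}(\cyl),\text{ as }h\downarrow0 .
\end{equation}
If $\phi$ is weakly superharmonic in a ball centered at the origin, then $\phi\ge P_h\phi$ by the maximum principle, and hence $\DD\phi\ge0$ in that ball. In particular, $\DD$ annihilates harmonic functions.

\begin{lemma}\label{lem:c}
Let $(v,w,V)$ be $\varepsilon$-admissible in $B_1$. Let $\psi\in H^2(B_1)\cap H^1_0(B_1)$ solve $-\Delta\psi=w$, and set $c:=\DD\psi\in H^1_{\rm loc}(\cyl)$.

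Then, a.e.\ in $\cyl$,
\begin{equation}\label{c:props}
c\ge0,\qquad(\Lambda+N+\partial_\tau)c=r^2w,\qquad\text{and}\qquad\DD w\le Vc .
\end{equation}
Moreover, for $r=e^\tau<1$,
\begin{equation}\label{c:mean}
\int_{\partial B_1}c(\tau,\theta)\d\theta=r^{2-n}\int_{B_r}w\d x
\end{equation}
and
\begin{equation}\label{c:h1}
\|c\|_{H^1((\tau-1,\tau)\times\partial B_1)}^2\le Cr^{4-n}\int_{B_r}w^2\d x .
\end{equation}
\end{lemma}

\begin{proof}
Since $\psi$ is superharmonic, $c\ge0$. The equation for $c$ is~\eqref{factor}.

Next, we average~\eqref{A2} in $y$ against the Poisson kernel that defines $P_h$, which gives $w-P_hw\le V(v-P_hv)$ a.e. By~\eqref{generator} and since $V$ is bounded, $\DD w\le V\DD v$. On the other hand, $\psi-v$ is superharmonic by~\eqref{A1}, and so $\DD v\le\DD\psi=c$. As $V\ge0$, this proves~\eqref{c:props}.

The function $\Lambda\psi$ has zero mean on each sphere. Hence~\eqref{c:mean} is the divergence theorem for $\psi$ in $B_r$.

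Finally, let $\psi_r\in H^1_0(B_r)$ solve $-\Delta\psi_r=w$ in $B_r$. Since $\psi-\psi_r$ is harmonic, $c=\DD\psi_r$ in $B_r$. The operator $\DD$ is bounded from $H^2$ to $H^1$ on $(\tau-1,\tau)\times\partial B_1$, uniformly in $\tau$. Therefore~\eqref{c:h1} follows from the $H^2$ estimate for the Dirichlet problem in a ball and scaling.
\end{proof}

We can now insert $c$ in the stability inequality.

\begin{proposition}\label{prop:weighted}
In the setting of Lemma~\ref{lem:c}, let $\eta=\eta(\tau)$ be Lipschitz, with compact support in $(-\infty,0)$.

Then
\begin{equation}\label{weighted}
\int_{\cyl}c^2\Big\{\frac{N(8-N)}4\,\eta^2+(N-2)\eta\eta'-(\eta')^2\Big\}
\le\varepsilon\int_{\cyl}\Big\{|\nabla_{\cyl}(c\eta)|^2+\frac{N^2}4c^2\eta^2\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
We estimate $J:=\int_{\cyl}r^2Vc^2\eta^2$ from both sides.

\step{1}{We prove that
\begin{equation}\label{lower}
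J\ge\int_{\cyl}|\nabla_{\cyl}(c\eta)|^2+\int_{\cyl}c^2\big\{2N\eta^2+(N-2)\eta\eta'-(\eta')^2\big\}.
\end{equation}}

By~\eqref{c:props},
\[
r^2Vc\ge r^2\DD w=(\Lambda+2-\partial_\tau)(r^2w).
\]
We multiply by $c\eta^2\ge0$ and integrate by parts. With the notation $y:=\Lambda c+c_\tau$, we have $r^2w=y+Nc$, and hence
\begin{equation}\label{expand}
\begin{split}
J&\ge\int_{\cyl}(y+Nc)\big\{(y+2c)\eta^2+2c\,\eta\eta'\big\}\\
&=\int_{\cyl}\big(y^2\eta^2+2yc\,\eta\eta'\big)+(N+2)\int_{\cyl}yc\,\eta^2+2N\int_{\cyl}c^2(\eta^2+\eta\eta').
\end{split}
\end{equation}
Expanding $c$ in spherical harmonics and integrating by parts in $\tau$, we see that
\[
\int_{\cyl}\big(c_\tau\,\Lambda c\;\eta^2+c\,\Lambda c\;\eta\eta'\big)=0 .
\]
Consequently, the first integral in the last line of~\eqref{expand} is
\[
\int_{\cyl}\big(y^2\eta^2+2yc\,\eta\eta'\big)=\int_{\cyl}\Big((\Lambda c)^2\eta^2+\big((c\eta)_\tau\big)^2-c^2(\eta')^2\Big).
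\]
For the second one we have
\[
\int_{\cyl}yc\,\eta^2=\int_{\cyl}\big(c\,\Lambda c\;\eta^2-c^2\eta\eta'\big).
\]
Since $\Lambda\ge0$ and $\Lambda(\Lambda+N)=-\Delta_\theta$,
\[
\int_{\partial B_1}\big((\Lambda c)^2+(N+2)\,c\,\Lambda c\big)\d\theta\ge\int_{\partial B_1}|\nabla_\theta c|^2\d\theta .
\]
Inserting the last three formulas in~\eqref{expand} yields~\eqref{lower}.

\step{2}{Conclusion.}

The function $\xi:=r^{-N/2}c\eta$ belongs to $H^1_0(B_1)$. As $\d x=r^n\d\tau\d\theta$, we have
\[
\int_{B_1}V\xi^2\d x=J\qquad\text{and}\qquad\int_{B_1}|\nabla\xi|^2\d x=\int_{\cyl}\Big\{|\nabla_{\cyl}(c\eta)|^2+\frac{N^2}4c^2\eta^2\Big\}.
\]
We combine~\eqref{A4} with~\eqref{lower} and use that $2N-N^2/4=N(8-N)/4$.
\end{proof}

\section{The Morrey estimate}\label{sec:morrey}

The restriction $n\le9$ enters in the next lemma. We fix $\beta:=3/10$, so that $\beta>\alpha$.

\begin{lemma}\label{lem:decay}
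Let $n\le9$ and $0<\varrho\le e^{-4}$. Let $(v,w,V)$ be $\varepsilon$-admissible in $B_1$, with $\varepsilon\le\varrho^{2\beta}$.

Then
\[
\varrho^{2-n}\int_{B_\varrho}w\le C\varrho^{\beta}[w]_{B_1},
\]
where $C$ is dimensional and, in particular, independent of $\varrho$.
\end{lemma}

\begin{proof}
We normalize $[w]_{B_1}=1$ and write $\varrho=e^{-T}$. By~\eqref{c:h1} and Lemma~\ref{lem:l2}, the squared $H^1$ norm of $c$ in $(\tau-1,\tau)\times\partial B_1$ is at most $Ce^{2\alpha\tau}$ for $\tau\le-2$. Adding over $\tau=-2,-3,\dots$, we get
\begin{equation}\label{c:global}
\|c\|_{H^1((-\infty,-2)\times\partial B_1)}\le C .
\end{equation}

Let $\chi(\tau)$ be equal to $1$ for $\tau\le-3$, to $0$ for $\tau\ge-2$, and affine in between. We take
\[
\eta(\tau):=\chi(\tau)\min\{e^{-\beta\tau},e^{\beta T}\}
\]
in~\eqref{weighted}. This function does not vanish near $-\infty$, but it is allowed thanks to~\eqref{c:global} and a cut-off argument. The right-hand side of~\eqref{weighted} is at most $C\varepsilon e^{2\beta T}\le C$.

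Consider now the expression in braces on the left-hand side. It is nonnegative for $\tau<-T$, it is bounded in absolute value by $C$ for $-3<\tau<-2$, and it vanishes for $\tau>-2$. For $-T<\tau<-3$ it equals
\[
\Big((2-\beta)(N+\beta)-\frac{N^2}4\Big)e^{-2\beta\tau}.
\]
The factor in parentheses is concave in $N$. Its values at $N=0$ and $N=7$ are $0.51$ and $0.16$, so it is positive for $2\le n\le9$. Using~\eqref{c:global} once more, we deduce that
\[
\int_{-T}^{-T+1}\int_{\partial B_1}c^2\d\theta\d\tau\le Ce^{-2\beta T}=C\varrho^{2\beta}.
\]
By~\eqref{c:mean}, $\int_{\partial B_1}c\d\theta\ge(e\varrho)^{2-n}\int_{B_\varrho}w$ for $\tau\in(-T,-T+1)$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

The Morrey norm on the right-hand side can be absorbed, in the spirit of a well-known argument of Simon~\cite{Simon}.

\begin{proof}[Proof of Proposition~\ref{prop:morrey}]
Let $\varrho\le e^{-4}$ be a dimensional constant to be chosen, and set $\varepsilon_0:=\varrho^{2\beta}$. We write $d_x:=1-|x|$ and
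\[
\mathcal N:=\sup\Big\{\Big(\frac{d_x}{\rho}\Big)^{n-2+\alpha}\int_{B_\rho(x)}w\ :\ x\in B_1,\ 0<\rho\le d_x/2\Big\}.
\]
This quantity is finite because $w$ is bounded.

Suppose first that $\rho\le\varrho\,d_x/4$, and let $R:=\rho/\varrho\le d_x/4$. Every ball $B_{\rho'}(y)\subset B_R(x)$ satisfies $d_y\ge3d_x/4$ and $\rho'\le d_y/2$. Hence $d_x^{\,n-2+\alpha}[w]_{B_R(x)}\le C\mathcal N$. Applying Lemma~\ref{lem:decay} in $B_R(x)$, after the scaling~\eqref{scaling}, we obtain
\[
\Big(\frac{d_x}{\rho}\Big)^{n-2+\alpha}\int_{B_\rho(x)}w\le C\varrho^{\beta-\alpha}d_x^{\,n-2+\alpha}[w]_{B_R(x)}\le C\varrho^{\beta-\alpha}\mathcal N .
\]
If instead $\rho>\varrho\,d_x/4$, the left-hand side is at most $(4/\varrho)^{n-2+\alpha}\|w\|_{L^1(B_1)}$. Choosing $\varrho$ so that $C\varrho^{\beta-\alpha}\le1/2$, we conclude that $\mathcal N\le C\|w\|_{L^1(B_1)}$.

Every ball $B_\rho(x)\subset B_{1/2}$ has $d_x\ge1/2$ and $\rho\le d_x/2$. Thus $[w]_{B_{1/2}}\le C\mathcal N$, which is the first bound in~\eqref{morrey}. The $L^2$ bound and~\eqref{upper} follow from Lemmas~\ref{lem:l2} and~\ref{lem:mean} applied in $B_{1/2}$.
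\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
The triple $(u,f(u),f'(u))$ is $0$-admissible in $B_1$. Indeed,~\eqref{A1} is the hypothesis,~\eqref{A2} is the convexity of $f$, and~\eqref{A3} is Lemma~\ref{lem:convex} with $g=f+s$. The theorem now follows from Proposition~\ref{prop:morrey}.
\end{proof}

\section{Proof of the $L^\infty$ estimate}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta:=f(t)/f'(t)$. In the first two steps we assume that $t_0=0$ and $0\le u\in H^1_0(\Omega)$. Condition~\eqref{steep} then reads $\delta\le t/K$.

\step{1}{We prove that there are dimensional constants $C_1$ and $K$ such that, if $\delta\le t/K$, then
\begin{equation}\label{gap}
\|u\|_{L^\infty(\Omega)}\le t+2C_1\delta\quad\Longrightarrow\quad\|u\|_{L^\infty(\Omega)}\le t+C_1\delta .
\end{equation}}

We will choose three dimensional constants $\ell$, $C_1$, and $K$, in this order. The generic constants $C$ in this step do not depend on them. Set
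\[
M:=t+2C_1\delta,\qquad R^2:=\frac{\ell}{f'(t)},
\]
and assume that $\|u\|_{L^\infty}\le M$. Since $f(t)R^2=\ell\delta$, the constant in~\eqref{eps} satisfies
\[
1+\varepsilon=\frac{(t+2C_1\delta)^2+\ell t\delta}{(t-\delta)^2}\le\frac{(1+2C_1/K)^2+\ell/K}{(1-1/K)^2}.
\]
Whatever $\ell$ and $C_1$ are, we can take $K>1$ so large that $\varepsilon\le\varepsilon_0$. Then, by Proposition~\ref{prop:boundary}, the triple $(u,w,V)$ defined there is $\varepsilon_0$-admissible in $B_R(x_0)$ for every $x_0\in\R^n$.

Let
\[
S:=\sup_{x_0\in\R^n}(w)_{B_R(x_0)}<\infty .
\]
After scaling, Proposition~\ref{prop:morrey} gives, for every $x_0$,
\begin{equation}\label{scaled:l2}
(w^2)_{B_{R/8}(x_0)}\le CS^2,
\end{equation}
and also
\begin{equation}\label{scaled:upper}
u(x)\le(u)_{B_{R/4}(x)}+CR^2S\quad\text{for a.e. }x\in\R^n .
\end{equation}

Next we bound $S$. Testing~\eqref{A4} with a cut-off function, we have
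\[
f'(t)\,\big|\{u>t\}\cap B_{R/8}(x_0)\big|\le\int_{B_{R/8}(x_0)}V\le CR^{n-2}.
\]
Hence $\{u>t\}$ occupies a fraction at most $C/\ell$ of $B_{R/8}(x_0)$. Outside this set, $w=f(t)$. By the Cauchy--Schwarz inequality and~\eqref{scaled:l2},
\[
(w)_{B_{R/8}(x_0)}\le f(t)+C\ell^{-1/2}S .
\]
A ball of radius $R$ is covered by a dimensional number of balls of radius $R/8$, and so $S\le Cf(t)+C\ell^{-1/2}S$. We fix $\ell$ such that $C\ell^{-1/2}\le1/2$, and obtain $S\le Cf(t)$.

By convexity, $u\le t+w/f'(t)$ everywhere. Therefore~\eqref{scaled:upper} yields
\[
u\le t+\frac{CS}{f'(t)}+CR^2S\le t+C(1+\ell)\delta .
\]
Taking $C_1:=C(1+\ell)$, and then $K$ as above, proves~\eqref{gap}.

\step{2}{We prove that $\|u\|_{L^\infty(\Omega)}\le t+C_1\delta$.}

For $\mu\in[0,1]$, let $u_\mu$ be the minimal solution of~\eqref{gelfand} with parameter $\mu$. By Lemma~\ref{lem:minimal}, these solutions are stable, $u_1=u$, and $m(\mu):=\|u_\mu\|_{L^\infty}$ is continuous in $[0,1]$, with $m(0)=0$.

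For $\mu>0$, replacing $f$ by $\mu f$ does not change $\delta$. Thus, by Step~1, $m$ takes no value in the interval $(t+C_1\delta,\,t+2C_1\delta]$. By continuity, $m(1)\le t+C_1\delta$.

\step{3}{Conclusion. General boundary values.}

Since $f(u)$ is bounded, $u$ is continuous in $\Omega$. Hence $\Omega':=\{u>t_0\}$ is a bounded open set, which we may assume to be nonempty.

We claim that $u-t_0\in H^1_0(\Omega')$. Indeed, for $h>0$ the function $z_h:=(u-t_0-h)_+$ belongs to $H^1_0(\Omega)$. If $\phi_k\in C_c^\infty(\Omega)$ converge to $z_h$ in $H^1$, then so do the functions $\min\{(\phi_k)_+,z_h\}$, which have compact support in $\Omega'$. It suffices to let $h\to0$.

It follows that $u-t_0$ is a nonnegative stable solution in $\Omega'$, with zero boundary values, for the nonlinearity $f(t_0+\cdot)$. Applying Step~2 at the level $t-t_0$, we obtain~\eqref{bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extremal}]
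For $\lambda<\lambda^*$, the solution $u_\lambda$ is stable by Lemma~\ref{lem:minimal}. In case (a), Theorem~\ref{thm:main} applied to $\lambda f$, with $t_0=0$, gives
\[
\|u_\lambda\|_{L^\infty(\Omega)}\le t+C\,\frac{f(t)}{f'(t)} .
\]
In case (b), a bound independent of $\lambda$ is given by Lemma~\ref{lem:regular}. In both cases $u_\lambda$ is then bounded in $H^1_0(\Omega)$, and $u^*$ solves~\eqref{gelfand} with $\lambda=\lambda^*$. Since $\Delta u^*$ is bounded, the last assertion follows from the linear theory~\cite[Theorem~8.29]{GT}.
\end{proof}

\begin{remark}\label{rem:window}
Hypothesis~\eqref{steep} is used only to make $\varepsilon$ small in~\eqref{eps}. It says that $f(t)/f'(t)$, the natural size of the oscillation of $u$ above the level $t$, is small compared with the gap between $t$ and the boundary values. In this regime, the stabilizing effect of the Dirichlet condition is negligible. When $tf'(t)/f(t)$ stays bounded, the effect may be of order one at all scales, and our argument does not apply.
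\end{remark}

\appendix

\section{Minimal solutions in open sets}\label{app:minimal}

The following facts are classical in smooth domains; see~\cite{Dupaigne}. We give proofs that use no regularity of $\partial\Omega$. Recall that the Dirichlet inverse $(-\Delta)^{-1}$ is order-preserving and bounded from $L^\infty(\Omega)$ to $H^1_0(\Omega)\cap L^\infty(\Omega)$. Recall also that solutions of~\eqref{gelfand} belong to $C^1(\Omega)$.

\begin{lemma}\label{lem:minimal}
Let $f\in C^1([0,\infty))$ be positive, nondecreasing, and convex, and let $u$ solve~\eqref{gelfand} for some $\lambda>0$. Then~\eqref{gelfand} has a minimal solution $u_\mu$ for each parameter $\mu\in[0,\lambda]$. Moreover:
\begin{enumerate}[label={\rm(\roman*)}]
\item $u_\mu$ is nondecreasing in $\mu$, and $\mu\mapsto\|u_\mu\|_{L^\infty}$ is continuous in $[0,\lambda]$;
\item $u_\mu$ is stable for $\mu<\lambda$;
\item if $u$ is stable, then $u=u_\lambda$.
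\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_{\mu,0}:=0$ and $u_{\mu,k+1}:=\mu(-\Delta)^{-1}f(u_{\mu,k})$. This sequence is nondecreasing in $k$, and it stays below every nonnegative bounded supersolution, in particular below $u$. Its limit is the minimal solution $u_\mu$.

(i) By induction, $u_{\mu,k}(x)$ is continuous, nondecreasing, and convex in $\mu$. Hence $\|u_\mu\|_{L^\infty}=\sup_{k,x}u_{\mu,k}(x)$ is finite, nondecreasing, convex, and lower semicontinuous in $[0,\lambda]$. Such a function is continuous.

(ii) The function $\phi:=u-u_\mu\ge0$ satisfies $-\Delta\phi\ge\mu f'(u_\mu)\phi+(\lambda-\mu)f(0)$. In particular, $\phi>0$ in $\Omega$. Testing with $\xi^2/\phi$, for $\xi\in C_c^\infty(\Omega)$, we get
\[
\mu\int_\Omega f'(u_\mu)\xi^2\le\int_\Omega\nabla\phi\cdot\nabla\Big(\frac{\xi^2}{\phi}\Big)\le\int_\Omega|\nabla\xi|^2 .
\]

(iii) Let $\phi:=u-u_\lambda\ge0$. By the stability of $u$,
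\[
\lambda\int_\Omega f'(u)\phi^2\le\int_\Omega|\nabla\phi|^2=\lambda\int_\Omega\big(f(u)-f(u_\lambda)\big)\phi .
\]
Convexity gives the opposite inequality between the first and last integrands. Thus $f$ is affine on $[u_\lambda(x),u(x)]$ for every $x\in\Omega$.

Suppose that $\phi\not\equiv0$ in a connected component $\Omega'$ of $\Omega$. Then $\phi>0$ in $\Omega'$, since $\phi$ is superharmonic. By connectedness, the open intervals $(u_\lambda(x),u(x))$ with $x\in\Omega'$ cover $(\inf_{\Omega'}u_\lambda,\sup_{\Omega'}u)$. The infimum is zero because $u_\lambda\in H^1_0(\Omega')$. Hence $f(z)=f(0)+bz$ on this interval, for some constant $b$, and
\[
-\Delta\phi=\lambda b\phi,\qquad-\Delta u=\lambda f(0)+\lambda bu\quad\text{in }\Omega' .
\]
Testing the first equation with $u$ and the second with $\phi$ gives $f(0)\int_{\Omega'}\phi=0$, a contradiction.
\end{proof}

Under~\eqref{hyp:f}, the function $(-\Delta)^{-1}1$ is a supersolution of~\eqref{gelfand} for small $\lambda$, and so $\lambda^*>0$. Testing~\eqref{gelfand} with a nonnegative first Dirichlet eigenfunction shows that $\lambda^*\inf_{z>0}f(z)/z\le\lambda_1(\Omega)$, and so $\lambda^*<\infty$.

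\section{Regularly varying nonlinearities}\label{app:regular}

Here we use the test functions of Crandall and Rabinowitz~\cite{CR} and of Nedev~\cite{Nedev}. In this appendix, constants may depend on $n$, $f$, and $\Omega$.

\begin{lemma}\label{lem:regular}
Let $n\le9$, let $f$ satisfy~\eqref{hyp:f}, and assume that $zf'(z)/f(z)\to p<\infty$ as $z\to\infty$. Then $\|u_\lambda\|_{L^\infty(\Omega)}\le C$ for all $\lambda<\lambda^*$.
\end{lemma}

\begin{proof}
Write $u=u_\lambda$ and $h(z):=f(z)/(1+z)$. We have $p\ge1$ and $h(z)\le C(1+z)^{p-3/4}$.

\step{1}{We prove that $\int_\Omega\big(f(u)+h(u)^5\big)\le C$.}

Let $g\in C^1([0,\infty))$ with $g(0)=0$, and set $G(z):=\int_0^z(g')^2$. Testing the stability inequality with $g(u)$ and the equation with $G(u)$, we obtain
\begin{equation}\label{oned}
\int_\Omega\big(f'(u)g(u)^2-f(u)G(u)\big)\le0 .
\end{equation}

If $p>1$, take $g(z)=z^{2p-1}$. Since $(2p-1)^2/(4p-3)<p$, for large $z$ the function $f'g^2-fG$ is bounded below by a positive multiple of $f(z)z^{4p-3}$. This in turn controls $f(z)+h(z)^5$ for large $z$, and the claim follows from~\eqref{oned}.

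If $p=1$, take $g=f-f(0)$ and fix $T$ with $f(T)\ge2f(0)+1$. For $z>T$, convexity gives $G(z)\le G(T)+f'(z)(f(z)-f(T))$, and hence
\[
f'(z)g(z)^2-f(z)G(z)\ge f(z)\big(f'(z)-G(T)\big).
\]
As $f'(z)\to\infty$,~\eqref{oned} yields $\int_\Omega f(u)\le C$. In this case $h^5\le Cf$, which proves the claim.

\step{2}{Conclusion.}

By Step~1, $\|u\|_{L^1}\le C$. We have $-\Delta u=\lambda h(u)(1+u)$ and $19/4>n/2$. By~\cite[Theorem~8.16]{GT}, which holds in any bounded open set, and H\"older's inequality,
\[
\|u\|_{L^\infty}\le C\|h(u)(1+u)\|_{L^{19/4}}\le C\|h(u)\|_{L^5}\|1+u\|_{L^{95}}\le C\|1+u\|_{L^\infty}^{94/95}.
\]
Since $u$ is bounded, the lemma follows.
\end{proof}

\end{document}
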